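\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nm}{\mathcal{N}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Positivity of $\beta$-Sums and $\beta$-Products in Every Dimension at $\beta=5/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sum and the product of two invariant random matrices with prescribed spectra can be defined for every $\beta>0$ through Bessel functions and Jack polynomials. They are conjectured to be probability measures, and the positivity of the high-temperature convolution is a limiting case of this conjecture. We prove the conjecture itself, for both operations, every size $N$ and all spectra, at $\beta=5/2$, a value with no underlying division algebra. The missing matrices are replaced by a random hyperbolic plane curve with an explicit law. The main step is a Dixon--Anderson integral for interlacing polynomials in three variables.
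\end{abstract}

\section{Introduction and Main Result}

Fix $\beta=2\theta>0$. A \emph{spectrum} is an unordered $N$-tuple $a$ of real numbers. We write $|a|=\sum_ia_i$, $\det a=\prod_ia_i$ and $\Delta(a)=\prod_{i<j}|a_i-a_j|$. The spectra $sa$ and $1/a$ are defined entrywise. The symbol $\doteq$ means equality up to a positive factor that depends only on $\beta$ and on the sizes or degrees involved.

The special functions that we need are all built from one Markov kernel.

\begin{definition}[Corner kernel]
Let $(w_1,\dots,w_N)$ have the Dirichlet law with parameters $(\theta,\dots,\theta)$. For a spectrum $a$ with distinct entries, $\D(a,\dd a')$ is the law of the $N-1$ zeros of $\sum_iw_i/(z-a_i)$. By the Dixon--Anderson integral \cite{And},
\begin{equation}\label{eq:DA}
\D(a,\dd a')\doteq\Delta(a)^{1-\beta}\,\Delta(a')\prod_{i,j}|a_i-a'_j|^{\theta-1}\,\dd a'
\end{equation}
on the set of $a'$ interlacing $a$.
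\end{definition}

Let $B_a(y)$, $y\in\C^N$, be the multivariate Bessel function, normalized by $B_a(0)=1$. Let $J_\nu$, $\nu=(\nu_1\ge\dots\ge\nu_N\ge0)$, be the Jack polynomial with parameter $\theta$, normalized by $J_\nu(1,\dots,1)=1$. Both are continuous in the spectrum.

\begin{proposition}[Branching rules, {\cite[Section 6]{OO}, \cite[Section 2]{GM}}]\label{prop:branch}
For $N=1$ we have $B_a(y)=e^{ay}$ and $J_\nu(a)=a^\nu$. For $N\ge2$,
\begin{align*}
B_a(y)&=\int e^{y_N(|a|-|a'|)}B_{a'}(y_1,\dots,y_{N-1})\,\D(a,\dd a'),\\
J_\nu(a)&=(\det a)^{\nu_N}\int J_{\nu^-}(a')\,\D(a,\dd a'),\qquad \nu^-=(\nu_i-\nu_N)_{i<N}.
\end{align*}
\end{proposition}

We can now state the result.

\begin{theorem}\label{thm:main}
Let $\beta=5/2$ and $N\ge1$.
\begin{enumerate}
\item[(i)] For all spectra $a,b$ of size $N$ there is a unique compactly supported probability measure $a\boxplus_\beta b$ on spectra such that
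\[
B_a(y)B_b(y)=\int B_c(y)\,(a\boxplus_\beta b)(\dd c),\qquad y\in\C^N.
\]
\item[(ii)] For all positive spectra $a,b$ of size $N$ there is a unique compactly supported probability measure $a\boxtimes_\beta b$ on positive spectra such that
\[
J_\nu(a)J_\nu(b)=\int J_\nu(c)\,(a\boxtimes_\beta b)(\dd c)\qquad\text{for all }\nu.
\]
\end{enumerate}
\end{theorem}

For $\beta=1,2,4$ these measures are the laws of the spectra of $A+B$ and $AB$, where $A,B$ are independent invariant real, complex or quaternionic matrices. For general $\beta$ they exist as distributions of total mass one, and their positivity is a well-known conjecture. It appears in \cite[Conjecture 2.1]{GM} and \cite[Section 1.2]{BCG}. In Dunkl theory it is the type $A$ case of the product formula conjecture \cite{Ros,RV}, and it would follow from Stanley's conjecture on Jack structure constants \cite[Conjecture 8.3]{Sta}. In the published literature that we know, the values settled for all $N$ and all spectra are $\beta=1,2,4$. R\"osler \cite{Ros} proved positivity on radial test functions for every $\beta$. Mergny \cite{Mer} recently proved that the limit of the $\beta$-sum as $N\to\infty$, $N\beta/2\to c$, introduced in \cite{MP,BCG}, is positive, and obtained a multiplicative counterpart.

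Theorem~\ref{thm:main} concerns the question behind that limit: it constructs the joint law of all the eigenvalues at finite $N$. The law is explicit, see Theorem~\ref{thm:model}. We do not prove the conjecture for all $\beta$. The value $5/2$ is forced by a cancellation in Proposition~\ref{prop:div}, and our theorem does not imply the one in \cite{Mer}.

Several ideas come from elsewhere. Helton and Vinnikov \cite{HV} proved that hyperbolic ternary forms are the polynomials $\det(z-sA-tB)$, and Speyer \cite{Spe} used these curves to study Horn's problem. Integrating one weight on interlacing pairs in two orders is Anderson's method for the Selberg integral \cite{And}. The linear problem defining our vector field is modelled on the spinor observables of the Ising model \cite{CHI}. We were led to the weight by the free field realizations of \cite{BMR}, and to $\theta=5/4$ by the collapsing level $-5/4$ of $\mathfrak{osp}(1|2)$ in \cite{AKMPP}. The proof uses no conformal field theory.

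Section~\ref{sec:forms} introduces interlacing forms and the random curve. Section~\ref{sec:proof} contains the proof, which has three stages. We first fix one curve of an interlacing pair and integrate over the other, using a volume-preserving vector field. We then show that a given curve produces the same constant whether it is the larger or the smaller member of the pair. An induction on $N$ concludes.

\section{Hyperbolic forms and interlacing pairs}\label{sec:forms}

Let $A_d$ be the space of real forms of degree $d$ in $(z,s,t)$, with $A_{-1}=0$. It carries Lebesgue measure in the monomial basis. Put $e=(1,0,0)$, and call $p$ \emph{monic} if $p(e)=1$. A form with $p(e)>0$ is \emph{hyperbolic} if $p(\cdot,s,t)$ has only real roots for all real $(s,t)$. It is \emph{strictly hyperbolic} if these roots are simple for $(s,t)\ne0$. It is \emph{smooth} if its complex projective curve is smooth, which holds for almost every form.

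We use two classical facts \cite{Gar,Ren}.
\begin{itemize}
\item[(H1)] The largest root of $p(\cdot,s,t)$ is a sublinear function of $(s,t)$, and the smallest is superlinear.
\item[(H2)] The \emph{hyperbolicity cone}, formed by the $e'\in\R^3$ for which all roots of $z\mapsto p(ze+e')$ are negative, is convex and contains $e$. If $p$ is smooth, every real line through a point of this cone meets the curve in $\deg p$ distinct real points.
\end{itemize}

For strictly hyperbolic $p\in A_n$ and $q\in A_{n-1}$, write $q\prec p$ if their roots strictly interlace for every real $(s,t)\neq0$. Given a strictly hyperbolic $p$, this is equivalent to $qp_z>0$ on the real curve $p=0$. Given a strictly hyperbolic $q$ of positive degree, it is equivalent to $p(e)>0$ together with $pq_z<0$ on the real curve $q=0$.

If $q\prec p$, the set $\Gamma=\{p=q=0\}\subset\mathbb{P}^2(\C)$ has no point with $(s:t)$ real. We therefore work in the chart $t=1$. Then $\Gamma$ is the disjoint union of $\Gamma_+=\Gamma\cap\{\im s>0\}$ and its complex conjugate. For almost every pair the intersection is transversal, and then
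\[
\#\Gamma_+=n(n-1)/2=\dim A_{n-2}.
\]
We write $\Res$ for the resultant of three ternary forms and put $\rho=|\Res(p,q,t)|$. Poisson's formula \cite[Chapter 13]{GKZ} reads
\begin{equation}\label{eq:poisson}
|\Res(p,q,h)|=\rho^{\deg h}\prod_{\gamma\in\Gamma}|h(\gamma)|.
\end{equation}

\begin{definition}[The weight]\label{def:weight}
Let $q\prec p$ be a transversal pair with $\deg p=n$, and let $\mathcal J=p_zq_s-p_sq_z$. Let $\lambda$ run over the monomials of degree $n-2$. Define
\[
T=\rho^{2(n-2)}\prod_{\gamma\in\Gamma}|\mathcal J(\gamma)|,\qquad
\Pi=\Big|\det\Big(\re\big[\lambda(\gamma)\sqrt{\ii/\mathcal J(\gamma)}\,\big]\Big)_{\gamma\in\Gamma_+,\,\lambda}\Big|,
\]
and
\[
\Psi(p,q)=\Pi^{1/2}\,T^{-1/8}.
\]
The choice of square roots does not matter. For monic strictly hyperbolic $p$ put
\[
F(p)=\int_{q\text{ monic},\ q\prec p}\Psi(p,q)\,\dd q .
\]
For $n=1$ the set $\Gamma$ is empty, $\Psi(p,q)=q^{1/4}$ and $F=1$.
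\end{definition}

Let $\mathcal H(a,b)$ be the set of monic hyperbolic $p\in A_N$ such that $p(z,1,0)$ has roots $a$ and $p(z,0,1)$ has roots $b$. It lies in an affine space parallel to $st\,A_{N-2}$. For $p\in\mathcal H(a,b)$, let $c(s,t)$ be the spectrum of roots of $p(\cdot,s,t)$. If $a,b$ are positive, $(0,0,-1)$ is in the hyperbolicity cone, so $x\mapsto p(0,1,-x)$ has $N$ real roots. We call this spectrum $c^\times$. By (H1),
\begin{equation}\label{eq:bounds}
\|c(s,t)\|_\infty\le|s|\,\|a\|_\infty+|t|\,\|b\|_\infty,\qquad
\frac{\min a}{\max b}\le c^\times_i\le\frac{\max a}{\min b}.
\end{equation}
For $p=\det(z-sA-tB)$, these are the spectra of $sA+tB$ and $AB^{-1}$. We shall prove the following stronger form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:model}
Let $\beta=5/2$. For all $a,b$ there is a probability measure $\mathbf P_{a,b}$ on $\mathcal H(a,b)$ such that
\begin{align}
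\E\,B_{c(s,t)}(y)&=B_{sa}(y)B_{tb}(y)&&\text{for all }s,t\in\R,\ y\in\C^N,\label{eq:add}\\
\E\,J_\nu(c^\times)&=J_\nu(a)J_\nu(1/b)&&\text{for all }\nu,\text{ if }a,b\text{ are positive}.\label{eq:mult}
\end{align}
For almost every $(a,b)$ one can take $\mathbf P_{a,b}(\dd p)\doteq\Delta(a)^{-3/2}\Delta(b)^{-3/2}F(p)\,\dd p$, where $\dd p$ is Lebesgue measure on the strictly hyperbolic part of $\mathcal H(a,b)$.
\end{theorem}

To control singularities we use a standard fact of real algebraic geometry, see \cite{YC}.

\begin{lemma}\label{lem:area}
Consider a semialgebraic family of sets of dimension at most $r$, contained in a fixed ball. Their $r$-dimensional areas are uniformly bounded. If $E$ is a fixed bounded semialgebraic set of dimension less than $r$, the area of the part within distance $\delta$ of $E$ tends to $0$ with $\delta$, uniformly in the family.
\end{lemma}

\begin{proof}
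The area is at most the sum of the volumes, counted with multiplicity, of the projections to the coordinate $r$-planes. Outside null sets, these multiplicities are bounded uniformly in the family. The projections of $\overline E$ are compact null sets.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

From now on $\beta=5/2$ and $\theta=5/4$.

\subsection{Residues on a fixed curve}

Fix a monic, smooth, strictly hyperbolic form $f$ of degree $n$, with complex curve $C$. The real locus $C(\R)$ is the boundary of $C_+=C\cap\{\im s>0\}$. We treat two cases together.
\begin{itemize}
\item \emph{Downward case.} Here $n\ge2$, $d=n-1$, $\sigma=1$, and $\ell$ is a real linear form whose line meets $C$ in $n$ distinct real points. For $g\in A_d$ put $\Psi(g)=\Psi(f,g)$.
\item \emph{Upward case.} Here $n\ge1$, $d=n+1$, $\sigma=-1$ and $\ell=st$. For $g\in A_d$ put $\Psi(g)=\Psi(g,f)$.
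\end{itemize}
The quantities in Definition~\ref{def:weight} depend only on the class of $g$ in the space $U$ of forms of degree $d$ modulo $f$. We regard them as functions on the open convex cone
\[
\K=\{g\in U:\ \sigma gf_z>0\text{ on }C(\R)\}.
\]
More precisely, they are defined on the subset $\K^\circ$ where $g$ has simple zeros on $C$.

Put $m=d-\deg\ell$ and $D=\dim A_m$. Then $m<n$, $2m=n+d-3$ and $\#\Gamma_+=D$, and the power of $\rho$ in $T$ is $2m$. Let $Z=C\cap\{\ell=0\}$, and let $\alpha(g)\in\R^Z$ be the vector of values of $g$ at fixed representatives of these points. The map $\alpha:U\to\R^Z$ is onto with kernel $\ell A_m$, by Noether's theorem and a dimension count. It sends $\K$ into an open orthant $\mathcal O$. The function
\[
R(g)=|\Res(f,g,\ell)|
\]
is a constant multiple of $\prod_{P\in Z}|\alpha_P(g)|$.

Let $\omega=\sigma\,\dd s/f_z$. This differential has no zero or pole in the chart $t=1$, and has order $n-3$ at the points at infinity. In both cases $\dd g=\mathcal J\omega$ at the points of $\Gamma$, and $\omega/g$ is positive along $\partial C_+$.

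Let $g\in\K^\circ$. At each $\gamma\in\Gamma_+$ choose a local coordinate $\zeta$, unique up to sign, with $g\omega/\ell^2=\ii\zeta\,\dd\zeta$. For $h\in U$ define $h_\gamma,h'_\gamma\in\C$ by
\[
h\omega/\ell^2=(h_\gamma+h'_\gamma\zeta+\cdots)\,\dd\zeta .
\]
Then $h_\gamma^2$ is $\ii$ times the residue of $h^2\omega/(\ell^2g)$ at $\gamma$. In particular $(\ell\lambda)_\gamma=\pm\lambda(\gamma)\sqrt{\ii/\mathcal J(\gamma)}$. So $\Pi$ is the absolute determinant of
\begin{equation}\label{eq:iso}
A_m\to\R^{\Gamma_+},\qquad\lambda\mapsto\big(\re(\ell\lambda)_\gamma\big)_\gamma .
\end{equation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] For $g\in\K^\circ$ and nonzero $\lambda\in A_m$,
\begin{equation}\label{eq:pos}
\sum_{\gamma\in\Gamma_+}(\ell\lambda)_\gamma^2=\frac1{2\pi}\int_{C(\R)}\frac{\lambda^2\omega}{g}>0 .
\end{equation}
Consequently \eqref{eq:iso} is invertible, and $\Psi$ is smooth and positive on $\K^\circ$.
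\item[(ii)] The restriction of $\alpha$ to $\overline\K$ is proper.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $2m-d=n-3$, the differential $\lambda^2\omega/g$ has poles only on $\Gamma$. The residue theorem on $C_+$ gives the equality. The integral is positive because $m<n$ prevents $\lambda$ from vanishing on $C$. For $\lambda$ in the kernel of \eqref{eq:iso} the left side would be nonpositive.

(ii) It suffices to show that $g\in\overline\K$ and $\alpha(g)=0$ imply $g=0$. Such a $g$ does not change sign along $C(\R)$, so it vanishes doubly on $Z$. Then $g\omega/\ell^2$ is holomorphic on $C$ and nonnegative along $\partial C_+$. Its integral over $\partial C_+$ is zero, so $g=0$.
\end{proof}

We write $\partial_h$ for differentiation with respect to $g$ in the direction $h\in U$.

\begin{lemma}\label{lem:var}
For fixed $h,y\in U$,
\begin{align}
\partial_h\,y_\gamma&=\ii\big(h_\gamma y'_\gamma+\tfrac12h'_\gamma y_\gamma\big),\label{eq:var1}\\
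\partial_h\log(TR^2)&=-6\sum_{\gamma\in\Gamma_+}\re(\ii h'_\gamma).\label{eq:var2}
\end{align}
\end{lemma}

\begin{proof}
In a fixed local coordinate $x$, write $g\omega/\ell^2=G\,\dd x$, and define $H$ and $Y$ likewise from $h$ and $y$. Then $y_\gamma=Y\sqrt{\ii/G_x}$, evaluated at the zero of $G$. Take $x=\zeta$. The zero of $\ii\zeta+\epsilon H$ is $\ii\epsilon h_\gamma+O(\epsilon^2)$, and the derivative there is $\ii(1-\ii\epsilon h'_\gamma)+O(\epsilon^2)$. This gives \eqref{eq:var1}.

For \eqref{eq:var2}, let $\chi_\gamma$ be the residue at $\gamma\in\Gamma$ of $H\,\dd x/(2\int_\gamma^xG\,\dd x)$. It does not depend on the coordinate, and
\[
\chi_\gamma=\frac{H_x}{G_x}-\frac{HG_{xx}}{3G_x^2}.
\]
With $x=\zeta$ we get $\chi_\gamma=-\ii h'_\gamma$ on $\Gamma_+$. Also $\chi_{\bar\gamma}=\overline{\chi_\gamma}$. So the right side of \eqref{eq:var2} is $3\sum_\Gamma\chi_\gamma$.

Now choose $x$ with $\dd x=\omega$, so that $G=g/\ell^2$, $H=h/\ell^2$ and $\mathcal J=g_x$. The zero $\gamma$ moves with velocity $-h/g_x$, and therefore
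\[
3\chi_\gamma=\frac{3h_x}{g_x}-\frac{hg_{xx}}{g_x^2}-\frac{2h\ell_x}{g_x\ell}
=\partial_h\log\big(\mathcal J(\gamma)\ell(\gamma)^2\big)+\frac{2h_x}{g_x}.
\]
The number $h_x/g_x$ is the residue of $\dd h/g$ at $\gamma$. At each point of $C\cap\{t=0\}$ this differential has residue $-d\,h/g$. The sum of $h/g$ over those points is $\partial_h\log\rho$. Hence
\[
3\sum_\Gamma\chi_\gamma=\partial_h\log\Big(\rho^{2d}\prod_\Gamma|\mathcal J\ell^2|\Big).
\]
By \eqref{eq:poisson}, the expression in parentheses is $TR^2$.
\end{proof}

\subsection{A volume-preserving vector field}

Fix $y^0\in U$. By Lemma~\ref{lem:basic}(i), for each $g\in\K^\circ$ there is a unique $y=V(g)$ with
\begin{equation}\label{eq:V}
y\in y^0+\ell A_m,\qquad \re y_\gamma=0\quad\text{for all }\gamma\in\Gamma_+ .
\end{equation}
This defines a smooth vector field $V$ on $\K^\circ$. Its image under $\alpha$ is the constant vector $\alpha(y^0)$, which is arbitrary.

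\begin{proposition}\label{prop:div}
The field $V$ is divergence-free for the measure $\Psi R^{-1/4}\,\dd g$ on $\K^\circ$.
\end{proposition}

\begin{proof}
Let $(E^\gamma)$ be the basis of $\ell A_m$ with $\re E^\gamma_\delta=1$ for $\delta=\gamma$ and $0$ otherwise. By \eqref{eq:pos}, $\sum_\delta(E^\gamma_\delta)^2$ is real. Its imaginary part is $2\im E^\gamma_\gamma$, so
\[
E^\gamma_\gamma=1 .
\]
Put $\kappa_\gamma=(E^\gamma)'_\gamma$. Differentiating \eqref{eq:V} with the help of \eqref{eq:var1} gives
\[
\partial_hV=-\sum_{\gamma\in\Gamma_+}\re\big[\ii\big(h_\gamma y'_\gamma+\tfrac12h'_\gamma y_\gamma\big)\big]E^\gamma .
\]
The trace of this linear map of $h$ is obtained by putting $h=E^\gamma$ in the coefficient of $E^\gamma$. Thus
\[
\operatorname{div}V=-\sum_{\gamma\in\Gamma_+}\re\big[\ii\big(y'_\gamma+\tfrac12\kappa_\gamma y_\gamma\big)\big].
\]
Jacobi's formula for the derivative of a determinant and \eqref{eq:var1} give
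\[
V\log\Pi=\sum_{\gamma\in\Gamma_+}\re\big[\ii\big(\kappa_\gamma y_\gamma+\tfrac12y'_\gamma\big)\big].
\]
The terms containing $\kappa_\gamma$ cancel in the following combination, and \eqref{eq:var2} identifies what remains:
\[
\operatorname{div}V+\tfrac12V\log\Pi=-\tfrac34\sum_{\gamma\in\Gamma_+}\re(\ii y'_\gamma)=\tfrac18V\log(TR^2).
\]
This says that $\operatorname{div}V+V\log(\Psi R^{-1/4})=0$.
\end{proof}

The exponent $1/4$ of $R$ will play the role of $\theta-1$ in \eqref{eq:DA}. This is what fixes $\beta$.

\subsection{A Dixon--Anderson integral on a curve}

\begin{proposition}\label{prop:DA}
In both cases there is a constant $K_\ell(f)\in(0,\infty)$ such that
\[
\int_{\{\lambda\in A_m:\ g+\ell\lambda\in\K^\circ\}}\Psi(g+\ell\lambda)\,\dd\lambda=K_\ell(f)\,R(g)^{1/4}
\qquad\text{whenever }\alpha(g)\in\mathcal O .
\]
\end{proposition}

In view of Proposition~\ref{prop:div}, the point is to show that no mass is lost where zeros of $g$ collide. In the following estimates, $g\in\K^\circ$ stays in a compact subset of $\overline\K\setminus\{0\}$, and the constants in $\lesssim$ and $\asymp$ are uniform there. Fix a Riemannian distance on $C$ and put
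\[
j_\gamma=\prod_{\delta\in\Gamma\setminus\{\gamma\}}\dist(\gamma,\delta).
\]
For these estimates, represent points of $\mathbb P^2(\C)$ by unit vectors. Weierstrass preparation and compactness give $|g(P)|\asymp\prod_\Gamma\dist(P,\gamma)$ on $C$. It follows that
\begin{equation}\label{eq:sizes}
T\asymp\prod_\Gamma j_\gamma,\qquad |(\ell\lambda)_\gamma|\asymp|\lambda(\gamma)|\,j_\gamma^{-1/2}.
\end{equation}
In the first relation, the factor $\rho^{2m}\asymp\prod_\Gamma|t(\gamma)|^{2m}$ compensates exactly for the use of the chart $t=1$ in the definition of $T$.

Let $\varpi_\gamma$ be the one-form $h\mapsto h_\gamma$ on $\K^\circ$, and let $\varpi_{\bar\gamma}$ be its conjugate. We saw in Lemma~\ref{lem:var} that the zero $\gamma$ has velocity $\ii h_\gamma$ in the coordinate $\zeta$. Hence
\begin{equation}\label{eq:oneform}
\varpi_\gamma=O\big(j_\gamma^{1/2}\big)\,\frac{\dd\gamma}{\dist(\gamma,Z)},
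\end{equation}
where $\dd\gamma$ is the differential of the moving zero in a fixed finite holomorphic atlas.

Consider the $2D\times D$ matrix $(\varpi_\gamma(\ell\lambda))$, with $\gamma\in\Gamma$ and $\lambda$ a monomial. Let $\Nm$ be the largest modulus of its $D\times D$ minors.

\begin{lemma}\label{lem:minor}
\begin{enumerate}
\item[(i)] Every minor of this matrix, of any size, is $O(\Nm)$. In particular $\Nm\gtrsim j_\gamma^{-1/2}\gtrsim1$ for all $\gamma$.
\item[(ii)] There is a set $S\subset\Gamma$ of size $D$, depending on $g$, such that $\prod_Sj_\gamma^{1/2}\lesssim T^{1/4}$ and
\[
\Psi\,\dd g=O\big(T^{-1/8}\Nm^{-1/2}\big)\ \dd\alpha\wedge\bigwedge_{\gamma\in S}\varpi_\gamma .
\]
The same formula without $\dd\alpha$ holds for $\Psi\,\dd\lambda$ on the fibers of $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $g$ is bounded, \eqref{eq:pos} shows that all singular values of the matrix are $\gtrsim1$. Their product is $\asymp\Nm$, so it dominates every minor. For the second claim apply \eqref{eq:sizes} to a monomial with $|\lambda(\gamma)|\gtrsim1$.

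(ii) Expanding the real parts in $\Pi$ gives $\Pi\lesssim\Nm$. By \eqref{eq:pos}, the column space is maximal isotropic for a diagonal quadratic form with entries $\pm1$. Complementary maximal minors therefore have the same modulus. Choose a minor of modulus $\Nm$. Among its row set and the complement, let $S$ be the one with the smaller product of the $j_\gamma$. Then \eqref{eq:sizes} gives the first claim. Up to a factor of constant modulus, $\dd g=\Nm^{-1}\dd\alpha\wedge\bigwedge_S\varpi_\gamma$, which gives the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:DA}]
Let $\alpha(g)$ stay in a compact subset of $\mathcal O$. By Lemma~\ref{lem:basic}(ii) the preceding estimates apply, and the zeros of $g$ stay away from $Z$. We measure areas after lifting $g$ to the tuple formed by $g$ and its zeros. The projection from the set of such tuples to $g$ is finite, proper and semialgebraic, so Lemma~\ref{lem:area} applies.

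\emph{Step 1: finiteness and continuity.} By Lemma~\ref{lem:minor} and \eqref{eq:oneform}, on each fiber $\Psi\,\dd\lambda$ is at most a constant times $T^{1/8}$ times the area measure. The region $T<\eta$ thus contributes $O(\eta^{1/8})$, uniformly. The region $T\ge\eta$ is compact in $\K^\circ$, because every element of $\partial\K$ has a multiple zero. So the fiber integral is finite and continuous in $\alpha$.

\emph{Step 2: $y=V(g)$ and the numbers $y_\gamma$ are bounded.} Write $y=y^0+\ell\lambda$. Remove from $C_+$ fixed small half-discs around the points of $Z$, on which $g$ is bounded away from zero. Apply the residue theorem to $y^2\omega/(\ell^2g)$ on the rest. Since $y_\gamma$ is imaginary, the boundary integral equals $-2\pi\sum_{\Gamma_+}|y_\gamma|^2$.

The real part of the boundary contributes a nonnegative amount. On the half-circles, the terms containing $y^0$ contribute $O(1+\|\lambda\|)$. The remaining term $\lambda^2\omega/g$ is holomorphic in the half-discs, so it can be integrated over their diameters instead. There it contributes at least $c\|\lambda\|^2$, with $c>0$. Hence
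\[
2\pi\sum_{\Gamma_+}|y_\gamma|^2+c\|\lambda\|^2\le O(1+\|\lambda\|),
\]
which proves the claim.

\emph{Step 3: the flux vanishes.} Let $\Xi=\Psi R^{-1/4}\dd g$, and let $\varphi$ be a smooth function with compact support in $\mathcal O$. For a regular value $\eta$ of $T$, Proposition~\ref{prop:div} and Stokes' theorem give
\begin{equation}\label{eq:stokes}
\int_{T>\eta}V(\varphi\circ\alpha)\,\Xi=\pm\int_{T=\eta}(\varphi\circ\alpha)\,\iota_V\Xi .
\end{equation}
Contract the formula of Lemma~\ref{lem:minor}(ii) with $V$ and use $\Nm\gtrsim j_\gamma^{-1/2}$. This bounds the density of $\iota_V\Xi$ with respect to area by a constant times
\begin{equation}\label{eq:flux}
T^{1/8}+\sum_{\gamma\in\Gamma_+}|y_\gamma|\,T^{1/8}j_\gamma^{-1/4}.
\end{equation}
Each distance occurs twice in $\prod_\Gamma j_\delta$, so $T\lesssim j_\gamma^2$. By Step 2, \eqref{eq:flux} is bounded.

We claim that \eqref{eq:flux} tends to $0$ when $g$ approaches a form with one real double zero and all other zeros simple. Only the term of the colliding pair needs attention. In a real local coordinate $x$, write this pair as $x_0\pm\ii\epsilon$. Then
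\[
\frac{y^2\omega}{\ell^2g}=\frac{Y(x)^2\,\dd x}{(x-x_0)^2+\epsilon^2},
\]
where $Y$ is holomorphic, uniformly bounded, and real on the real axis. Thus $y_\gamma=\pm Y(x_0+\ii\epsilon)/\sqrt{2\epsilon}$. The real part of $Y(x_0+\ii\epsilon)$ is zero by \eqref{eq:V}, and its imaginary part is $O(\epsilon)$. So $y_\gamma=O(\sqrt\epsilon)$, which proves the claim.

All other forms with a multiple zero lie in a semialgebraic set of codimension at least $2$. Indeed, the complex forms with a multiple zero make up the dual hypersurface of $C$, embedded by forms of degree $d$. Its general point has exactly one double zero and no other multiple zero \cite[Chapter 1]{GKZ}, and for a real form that zero must be real.

By Lemma~\ref{lem:area}, the part of $\{T=\eta\}$ near this exceptional set has uniformly small area. The rest has bounded area, and \eqref{eq:flux} tends to $0$ uniformly on it as $\eta\to0$. So the right side of \eqref{eq:stokes} tends to $0$.

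Since $\alpha(y^0)$ is arbitrary, all first derivatives of the image of $\Xi$ under $\alpha$ vanish on $\mathcal O$. This image is therefore a multiple of Lebesgue measure, and the multiple is positive because $\K$ is nonempty. By Step 1 the identity holds on every fiber.
\end{proof}

The downward case shows that a corner of the curve restricts to a corner of the spectrum on every line.

\begin{proposition}\label{prop:down}
Let $f$ be as above with $n\ge2$, and let $a$ be the roots of $f(z,1,0)$.
\begin{enumerate}
\item[(i)] $F(f)\doteq\Delta(a)^{3/2}K_t(f)<\infty$.
\item[(ii)] Let $e'$ lie in the hyperbolicity cone of $f$, and let $e''\in\R^3\setminus\R e'$. Let $q\prec f$ be a random monic form with law proportional to $(f(e')/q(e'))^{n\theta}\,\Psi(f,q)\,\dd q$. If $c$ and $c'$ are the roots in $x$ of $f(xe'+e'')$ and $q(xe'+e'')$, then $c'\sim\D(c,\cdot)$.
\end{enumerate}
\end{proposition}

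\begin{proof}
(i) Use Proposition~\ref{prop:DA} with $\ell=t$. If $a'$ are the roots of the monic polynomial $q(z,1,0)$, then $R=\prod|a_i-a'_j|$, and Lebesgue measure on these polynomials is $\Delta(a')\,\dd a'$. Now integrate using \eqref{eq:DA}.

(ii) For any $q\prec f$, write $(q/f)(xe'+e'')=\sum_iw_i/(x-c_i)$. Then $\sum_iw_i=q(e')/f(e')$. By (H2), the derivative of $f$ in the direction $e'$ does not vanish on $C(\R)$. By convexity of the cone it has the sign of $f_z$ there. So all $w_i$ are positive.

Apply Proposition~\ref{prop:DA} to the line through $e'$ and $e''$. It says that the image of $\Psi\,\dd q$ in the variables $w_i$ is a multiple of $\prod_iw_i^{\theta-1}\dd w_i$. Under the normalized measure $e^{-q(e')/f(e')}\Psi\,\dd q$, the $w_i$ are thus independent Gamma variables of shape $\theta$, and $c'\sim\D(c,\cdot)$.

As functions of $q$, $\Pi$ is homogeneous of degree $-D/2$ and $T$ of degree $2D+2n(n-2)$. Since $D=n(n-1)/2$ and $\dim A_{n-1}=D+n$, the measure $\Psi\,\dd q$ is homogeneous of degree $5n/4=n\theta$. Integrating out the scale $q(e)$ leaves the stated law on monic forms.
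\end{proof}

For $n=1$ we put $K_t(f)=1$. Then Proposition~\ref{prop:DA} with $\ell=t$ and Proposition~\ref{prop:down}(i) hold trivially.

\subsection{Comparison of the upward and downward constants}

\begin{proposition}\label{prop:link}
Let $f\in\mathcal H(a,b)$ be smooth and strictly hyperbolic, of degree $n\ge1$. Then
\[
K_{st}(f)\doteq\Delta(b)^{-3/2}K_t(f)\doteq\Delta(a)^{-3/2}\Delta(b)^{-3/2}F(f).
\]
\end{proposition}

\begin{proof}
The second relation is Proposition~\ref{prop:down}(i). For the first, we let the values of $g$ on the line $s=0$ tend to zero.

Write $\Delta=\Delta(b)$ and $Q_j=(b_j,0,1)$, so that $\prod_j|f_z(Q_j)|=\Delta^2$. Fix $q^0\prec f$. For $\epsilon>0$, the forms
\[
g=-\big(s^2q+\epsilon\,st\,v(z,t)+\epsilon^2t^2f_z(z,0,t)\big)
\]
make up one fiber of $\alpha$ in the upward case. Here $q\in q^0+tA_{n-2}$, and $v$ runs over binary forms of degree $n-1$. Put
\[
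w_j=q(Q_j)/f_z(Q_j),\qquad u_j=v(Q_j)/f_z(Q_j).
\]
On this fiber $\rho=|\Res(f,q^0,t)|$ is constant, $R=\rho\,\epsilon^{2n}\Delta^2$, and $\dd\lambda=\epsilon^n\Delta\,\dd q\,\dd u$. By Proposition~\ref{prop:DA}, the measure $\mu_\epsilon=\epsilon^{-n/2}\Psi(g,f)\,\dd\lambda$ on $\{g\in\K^\circ\}$ has total mass
\begin{equation}\label{eq:mass}
K_{st}(f)\,\rho^{1/4}\Delta^{1/2}.
\end{equation}

\emph{Step 1: the pointwise limit.} Near $Q_j$ use the coordinate $s=\epsilon x$ on $C$. Then
\[
g=-\epsilon^2f_z(Q_j)\big(w_jx^2+u_jx+1+O(\epsilon)\big).
\]
Let $\Omega$ be the set of $(q,u)$ such that $q\prec f$ is transversal and $u_j^2<4w_j$ for all $j$. Put $d_j=(4w_j-u_j^2)^{1/2}$. On compact subsets of $\Omega$ we have $g\in\K^\circ$ for small $\epsilon$. The zeros of $g$ are then of two kinds.
\begin{itemize}
\item One conjugate pair tends to each $Q_j$. At its upper point, $\mathcal J\sim\ii\,\epsilon d_jf_z(Q_j)^2$.
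\item The other zeros tend to the zeros of $q$. There $\mathcal J$ tends to $s^2$ times the Jacobian of the pair $(f,q)$.
\end{itemize}
By \eqref{eq:poisson}, $\rho$ times the product of $|s|$ over the zeros of $q$ equals $|\Res(f,q,s)|=\Delta^2\prod_jw_j$. Therefore
\[
T(g,f)\sim T(f,q)\,\Delta^{12}\prod_j(\epsilon d_jw_j)^2 .
\]
For $\Pi$, split $A_{n-1}$ into $sA_{n-2}$ and the binary forms in $(z,t)$. Multiply the $n$ rows of the first kind by $\sqrt\epsilon$. The matrix then becomes block triangular in the limit. One diagonal block is the matrix of $\Pi(f,q)$, and the other is a Vandermonde matrix with rescaled rows. This gives
\[
\Pi(g,f)\sim\Pi(f,q)\,\Delta^{-1}\prod_j(\epsilon d_j)^{-1/2}.
\]
So the density of $\mu_\epsilon$ with respect to $\dd q\,\dd u$ converges, locally uniformly on $\Omega$, to
\[
\Delta^{-1}\,\Psi(f,q)\prod_jd_j^{-1/2}w_j^{-1/4}.
\]
The integral of $d_j^{-1/2}$ over $u_j$ is a constant times $w_j^{1/4}$. The limit thus has total mass $\doteq\Delta^{-1}K_t(f)\rho^{1/4}$. Comparison with \eqref{eq:mass} proves the proposition, provided that no mass escapes from $\Omega$.

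\emph{Step 2: a uniform bound.} On the support of $\mu_\epsilon$, the form $g$ is bounded by Lemma~\ref{lem:basic}(ii), and hence so is $q$. Its values on $C\cap\{t=0\}$ are fixed and nonzero. So $g$ stays away from $0$, its zeros stay away from $t=0$, and Lemma~\ref{lem:minor} applies. The $u_j$ are bounded too, since a function of constant sign with bounded second derivative satisfies $|\dd g/\dd s|^2\lesssim|g|$.

Fix a small disc around each $Q_j$. Let $r_{j,1}\le r_{j,2}\le\cdots$ be the values of $|s|$ at the points of $\Gamma_+$ in that disc. For small $\epsilon$ there is at least one such point. We have
\[
\prod_ir_{j,i}\asymp\epsilon,\qquad T\lesssim\prod_{j,i}r_{j,i}^{\,2+8(i-1)},\qquad\Nm\gtrsim\prod_jr_{j,1}^{-1/2}.
\]
The first relation expresses $|g(Q_j)|\asymp\epsilon^2$. The second follows from \eqref{eq:sizes}, on bounding the distance between two zeros by a constant times the larger modulus. The third follows from Lemma~\ref{lem:minor}(i), applied to the $n$ zeros nearest to the $Q_j$ and the monomials in $(z,t)$. Together they give
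\begin{equation}\label{eq:gain}
T^{1/8}\Nm^{-1/2}\lesssim\epsilon^{n/2}\prod_j\prod_{i\ge2}r_{j,i}^{3/4}.
\end{equation}

We now measure area on the fiber in the bounded semialgebraic coordinates consisting of $q$, $u$, and the values of $z$, $|s|^{1/2}$ and $s/|s|$ at the zeros. Near $Q_j$, the form $\dd\gamma/\dist(\gamma,Z)$ in \eqref{eq:oneform} is a bounded multiple of $\dd\log|s|+\ii\,\dd\arg s$. Only the terms $\dd\log r_{j,i}$ are unbounded.

We can eliminate $\dd\log r_{j,1}$ as follows. Take a differential $\phi$ on $C$ whose only poles are simple ones at $Q_j$ and at a point with $t=0$. The residue theorem for $\ell\lambda\phi/g$ gives $\sum_\Gamma\phi(\dd\gamma)=0$ along the fiber. Hence $\sum_i\dd\log r_{j,i}$ is a bounded one-form.

After this elimination, each $\dd\log r_{j,i}=2r_{j,i}^{-1/2}\dd r_{j,i}^{1/2}$ with $i\ge2$ occurs at most once in any wedge product. Lemma~\ref{lem:minor}(ii) and \eqref{eq:gain} therefore give
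\begin{equation}\label{eq:dom}
\mu_\epsilon\lesssim\prod_j\prod_{i\ge2}r_{j,i}^{1/4}\cdot\text{area}.
\end{equation}

\emph{Step 3: no mass escapes.} Fix $\delta>0$. By \eqref{eq:dom} and Lemma~\ref{lem:area}, the region where some $r_{j,2}<\delta$ has mass $O(\delta^{1/4})$.

Consider a limit point $(q,u)$ of the remaining region as $\epsilon\to0$. It satisfies $qf_z\ge0$ on $C(\R)$ and $u_j^2\le4w_j$. Moreover $w_j>0$, since otherwise more than two zeros of $g$ would tend to $Q_j$. So the coordinates of Step 2 extend continuously to $\epsilon=0$ at such points. A limit point outside $\Omega$ has $u_j^2=4w_j$ for some $j$, or else $q$ has a multiple zero on $C$. These points form a semialgebraic set of dimension less than $D$. By \eqref{eq:dom} and Lemma~\ref{lem:area}, a small neighbourhood of this set has uniformly small mass. For small $\epsilon$, what is left lies in a fixed compact subset of $\Omega$, where Step 1 applies.
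\end{proof}

\subsection{Proof of Part-(i) of Thm.~\ref{thm:main} for almost all spectra}

Let $\mathbf Q_N$ be the measure $\Psi(p,q)\,\dd p\,\dd q$ on monic pairs $q\prec p$ with $\deg p=N$. Define spectra by $p\in\mathcal H(a,b)$ and $q\in\mathcal H(a',b')$.

\begin{proposition}\label{prop:joint}
For every $N$ there are probability measures $\mathbf P_{a,b}$ on $\mathcal H(a,b)$, defined for almost every $(a,b)$, such that
\begin{equation}\label{eq:disint}
F(p)\,\dd p\doteq\Delta(a)^\beta\Delta(b)^\beta\,\dd a\,\dd b\ \mathbf P_{a,b}(\dd p).
\end{equation}
For $N\ge2$ and almost every $(a,b)$, the conditional law of $(p,q)$ under $\mathbf Q_N$ has the following properties.
\begin{enumerate}
\item[(a)] $p\sim\mathbf P_{a,b}$, and given $p$, the form $q$ has density $\Psi(p,q)/F(p)$.
\item[(b)] $a'\sim\D(a,\cdot)$ and $b'\sim\D(b,\cdot)$ are independent, and given them, $q\sim\mathbf P_{a',b'}$.
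\end{enumerate}
\end{proposition}

\begin{proof}
For $N=1$, \eqref{eq:disint} holds with $\mathbf P_{a,b}$ the point mass at $z-sa-tb$. Assume it for $N-1$. Lebesgue measure on monic forms is
\begin{equation}\label{eq:leb}
\dd p=\Delta(a)\Delta(b)\,\dd a\,\dd b\,\dd\lambda,
\end{equation}
where $st\lambda$ collects the monomials of $p$ divisible by $st$. Integrate over $\lambda$ using Propositions~\ref{prop:DA} and~\ref{prop:link} with $f=q$. Up to a constant, the image of $\mathbf Q_N$ in the variables $(a,b,q)$ is
\[
F(q)\,\dd q\cdot\frac{\Delta(a)}{\Delta(a')^{3/2}}\prod_{i,j}|a_i-a'_j|^{1/4}\,\dd a\cdot\frac{\Delta(b)}{\Delta(b')^{3/2}}\prod_{i,j}|b_i-b'_j|^{1/4}\,\dd b,
\]
restricted to interlacing spectra. By the induction hypothesis and \eqref{eq:DA}, this is a constant multiple of
\[
\Delta(a)^\beta\Delta(b)^\beta\,\dd a\,\dd b\ \D(a,\dd a')\,\D(b,\dd b')\,\mathbf P_{a',b'}(\dd q).
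\]
This proves (b) and identifies the image of $\mathbf Q_N$ in $(a,b)$. Its image in $p$ is $F(p)\,\dd p$ by definition, which gives \eqref{eq:disint} and (a).
\end{proof}

Equations \eqref{eq:disint} and \eqref{eq:leb} give the density stated in Theorem~\ref{thm:model}.

We prove \eqref{eq:add} for almost every $(a,b)$ by induction on $N$. The cases $N=1$ and $(s,t)=0$ are clear. Otherwise let $c$ and $c'$ be the roots of $p(\cdot,s,t)$ and $q(\cdot,s,t)$. By (a) and Proposition~\ref{prop:down}(ii) with $e'=e$, the law of $c'$ given $p$ is $\D(c,\cdot)$. Also $|c|=s|a|+t|b|$ and $|c'|=s|a'|+t|b'|$.

Write $y^-=(y_1,\dots,y_{N-1})$. We use the branching rule, then (b) and the induction hypothesis, and then the branching rule again:
\begin{align*}
\E\,B_c(y)&=\E\big[e^{y_N(|c|-|c'|)}B_{c'}(y^-)\big]\\
&=\E\big[e^{sy_N(|a|-|a'|)}B_{sa'}(y^-)\big]\ \E\big[e^{ty_N(|b|-|b'|)}B_{tb'}(y^-)\big]\\
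&=B_{sa}(y)B_{tb}(y).
\end{align*}
The almost-everywhere induction hypothesis suffices because $(a',b')$ has a density.

\subsection{Proof of Part-(ii) of Thm.~\ref{thm:main} for almost all spectra}

Let $a,b$ be positive. For $N=1$ we have $c^\times=a/b$, and \eqref{eq:mult} is clear. For $N\ge2$ put $e'=(0,0,-1)$, so that $p(e')=\det b$ and $q(e')=\det b'$. Multiply the conditional law of Proposition~\ref{prop:joint} by
\[
(\det b/\det b')^{N\theta}
\]
and normalize. Write $\widetilde\E$ for the new expectation.

Before this change of measure, the law of $b'$ given $p$ is $\D(b,\cdot)$. So the conditional mean of the factor given $p$ is finite and depends only on $b$. The law of $p$ is therefore still $\mathbf P_{a,b}$.

After the change of measure, the law of $q$ given $p$ is the one in Proposition~\ref{prop:down}(ii). Let $c=c^\times$, and let $c'$ be the corresponding spectrum of $q$. Taking $e''=(0,1,0)$ shows that $c'\sim\D(c,\cdot)$ given $p$. Taking $e''=-e$, for which $p(xe'+e'')=\prod_i(xb_i-1)$, shows that $1/b'\sim\D(1/b,\cdot)$.

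The factor involves only $b'$. So by (b), $a'\sim\D(a,\cdot)$ remains independent of $b'$, and $q\sim\mathbf P_{a',b'}$ given both. Finally $\det c=\det a/\det b$. By induction and the branching rule,
\begin{align*}
\E\,J_\nu(c)&=\Big(\frac{\det a}{\det b}\Big)^{\nu_N}\widetilde\E\,J_{\nu^-}(c')\\
&=\Big(\frac{\det a}{\det b}\Big)^{\nu_N}\widetilde\E\,J_{\nu^-}(a')\ \widetilde\E\,J_{\nu^-}(1/b')
=J_\nu(a)J_\nu(1/b).
\end{align*}

\subsection{Proof of Thms.~\ref{thm:main} and~\ref{thm:model} for arbitrary spectra}

Approximate a given pair $(a,b)$ by pairs for which the last two subsections apply. By \eqref{eq:bounds}, the corresponding measures live on a fixed compact set of monic hyperbolic forms. A subsequence converges weakly to a probability measure $\mathbf P_{a,b}$ on $\mathcal H(a,b)$. Roots depend continuously on the form, so \eqref{eq:add} and \eqref{eq:mult} pass to the limit. This proves Theorem~\ref{thm:model}.

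For Theorem~\ref{thm:main}, let $a\boxplus_\beta b$ be the law of $c(1,1)$ under $\mathbf P_{a,b}$, and let $a\boxtimes_\beta b$ be the law of $c^\times$ under $\mathbf P_{a,1/b}$. Both have compact support by \eqref{eq:bounds}. The Jack polynomials span the symmetric polynomials in $c$, and so do the Taylor coefficients of $B_c(y)$ at $y=0$ \cite[Section 4]{OO}. The two product formulas therefore determine all symmetric moments, which gives uniqueness. \qed

\end{document}
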